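\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor,mdframed}
\usepackage[colorlinks,linkcolor=red!60!black,citecolor=green!45!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Col}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Nh}{N^{\mathrm{h}}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\cR}{\mathcal{R}}

\title{Online Bipartite Edge Coloring with $\Delta+\Theta(\sqrt{\Delta+\log n})$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized online algorithm that, with high probability, edge colors $n$-node bipartite graphs of maximum degree $\Delta$ with $\Delta+O(\sqrt{\Delta+\log n})$ colors under adversarial one-sided vertex arrivals. This improves the $\Delta+O(\Delta^{2/3}\log^{1/3}n)$ bound of Blikstad, Svensson, Vintan and Wajc, and answers their open question. The better of this algorithm and greedy has the optimal additive term, up to a constant factor, in every regime of $\Delta$. We also obtain a deterministic algorithm using $\Delta+O(\sqrt{\Delta\log n\log\Delta})$ colors.
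\end{abstract}

\section{Introduction}

By K\"onig's theorem \cite{konig}, the edges of a bipartite graph of maximum degree $\Delta$ can be properly colored with $\Delta$ colors. We ask how many extra colors are needed when the nodes of one side arrive \emph{online} and their edges must be colored on arrival. The greedy algorithm uses $2\Delta-1$ colors. Bar-Noy, Motwani and Naor \cite{BMN} showed that it cannot be beaten deterministically when $\Delta=O(\log n)$, nor with randomization when $\Delta=O(\sqrt{\log n})$.

Cohen, Peng and Wajc \cite{CPW} achieved $\Delta(1+o(1))$ colors for $\Delta=\omega(\log n)$, and showed that $\Omega(\sqrt\Delta)$ extra colors are necessary. Blikstad, Svensson, Vintan and Wajc \cite{simple} reduced the number of extra colors to $O(\Delta^{2/3}\log^{1/3}n)$. They proved this tight for their algorithm and asked whether the lower bound can be matched. Later work by the same authors reached $\Delta(1+o(1))$ colors under edge arrivals in general graphs \cite{easy}, and beat greedy deterministically \cite{det}. Most recently, \cite{sharp} obtained $\Delta+O(\Delta^{15/16}\log^{1/16}n)$ colors deterministically, and $\Delta(1+o(1))$ colors with randomization whenever $\Delta=\omega(\sqrt{\log n})$. None of these works lowers the exponent $2/3$. We determine the additive term up to a constant factor.

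\begin{theorem}[See Theorems \ref{thm:alg} and \ref{thm:lower}]\label{thm:main}
There is a randomized online algorithm that, under one-sided vertex arrivals, edge colors any $n$-node bipartite graph of maximum degree $\Delta$ with
\[\Delta+O\big(\sqrt{\Delta+\log n}\big)\]
colors, with probability at least $1-1/n$. Conversely, for $\Delta$ above an absolute constant and $n\geq4\Delta$, every online algorithm that succeeds with probability at least $1/2$ needs $\Delta+\Omega(\min\{\Delta,\sqrt{\Delta+\log n}\})$ colors.
\end{theorem}

So the lower bound of \cite{CPW} is tight whenever $\Delta=\Omega(\log n)$. For $\sqrt{\log n}\leq\Delta\leq\log n$, the right number of extra colors is $\Theta(\sqrt{\log n})$. The theorem follows because our algorithm, given $q\geq C\sqrt\Delta$ extra colors, fails with probability only $n\cdot e^{-\Omega(q^2)}$. Tail bounds this strong also handle adaptive adversaries, and so improve the deterministic bound of \cite{sharp} in our arrival model.

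\begin{theorem}[See Section \ref{sec:det}]\label{thm:det}
In the same model, there is a deterministic online algorithm using $\Delta+O\big(\sqrt{\Delta\log n\cdot\log(2+\Delta/\log n)}\big)$ colors.
\end{theorem}

Deterministic algorithms need $\Omega(\min\{\Delta,\sqrt{\Delta\log(n/\Delta)}\})$ extra colors (Theorem \ref{thm:lower}). We do not close this remaining gap. Our concern is the number of colors, and we make no claim about running time.

We keep the template of \cite{simple}: on each arrival, round a fractional matching between neighbors and colors. The martingale viewpoint comes from \cite{easy}, and failure probabilities exponentially small in $\Delta^2$ are exploited in \cite{sharp}. We add a different choice of fractional matching, and a rounding lemma under which the neighbors behave almost independently.

\section{Online bipartite edge coloring with an optimal additive term}

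\paragraph{Problem statement.} The adversary fixes a simple bipartite graph $G$ and an order of its \emph{online} nodes. The algorithm knows $n$, $\Delta$ and the \emph{offline} nodes. In step $t$ it sees the online node $w_t$ and its neighborhood $N_G(w_t)$, and must permanently color the edges of $w_t$ so that adjacent edges get different colors.

\paragraph{Parameters and notation.} The palette is $\Col=[K]$, where $K:=\Delta+q$. Fix a small constant $\delta>0$, and then a constant $\kappa>0$ that is small in terms of $\delta$. In this section, $O(\cdot)$ and $\Omega(\cdot)$ hide absolute constants that do \emph{not} depend on $\delta$ or $\kappa$. We set
\[\eps:=q/K,\qquad L:=\kappa^2q^2,\qquad\text{and assume that } q\leq\Delta \text{ and } L\geq10K.\]
In particular, $q$ is large and $1/q\leq\kappa^2\eps$. For a matrix $a$ indexed by nodes and colors, $a_v$ is its row $v$, and $a(U,S)=\sum_{v\in U}a_v(S)=\sum_{v\in U,c\in S}a_{vc}$. For color sets $S$ and $T$ we write $\sigma=|S|/K$ and $\tau=|T|/K$. The uniform distribution on $\Col$ is $u$. A superscript $t$ refers to the start of step $t$, and is dropped when clear.

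Let $N_t$ be $N_G(w_t)$ padded with fresh \emph{dummy} offline nodes to size $m:=K-\lceil\delta q\rceil\geq K/2$. For $v\in N_t$, let $k^t_v>q$ be $K$ minus the number of earlier edges of $v$, and put $V_t(U):=\sum_{v\in U}1/k_v^t$. The \emph{scales} are the elements of $J:=\{K,K/2,K/4,\dots\}\cap(q,K]$. The set $N_{t,j}$ consists of the $v\in N_t$ with $j/2<k^t_v\leq j$. Define
\[\nu_j:=\max\{j/K,\,q/j\},\qquad\omega_j:=\nu_j^{1/52},\qquad A_t:=\sum_{j\in J}\omega_jV_t(N_{t,j}).\]
Then $\eps\leq\nu_j^2$, $\sum_j\nu_j\leq4$ and $\sum_j\omega_j=O(1)$. Scale $j$ is \emph{light} at time $t$ if $\omega_j^2A_t<1$, and \emph{heavy} otherwise. Let $\Nh_t$ be the union of the $N_{t,j}$ over heavy $j$. The set $H_t$ of \emph{helpers} consists of the $\lceil m/2\rceil$ nodes of $N_t$ with the largest $k_v^t$, with ties broken in a fixed order. All these objects depend only on the input. They satisfy
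\begin{gather}
1/2\leq A_t\leq K/q,\qquad V_t(\Nh_t)\leq A_t^{3/2},\label{eq:heavy}\\
V_t(N_{t,j})\leq\omega_j^{-3}\quad\text{and}\quad\min_{v\in H_t}k_v^t\geq K\omega_j^3/8\qquad\text{for every light }j.\label{eq:light}
\end{gather}
Only the last inequality is not immediate. If the minimum is $k$, then at least $K/4$ nodes have $k_v\leq k$. Each contributes at least $(K/k)^{2/3}/K$ to $A_t$, so $K/k\leq8A_t^{3/2}\leq8\omega_j^{-3}$.

\paragraph{Our algorithm.} In \cite{simple}, each offline node takes a uniformly random available color, which is possible only if no color is overloaded. We relax this in two ways.

First, a node may \emph{discard} colors. Each offline node $v$ keeps a working palette $Q_v$, initially $\Col$, and $\pi_v$ denotes the uniform distribution on $Q_v$. If $v$ discards a color with probability $\eta$, it can draw the color it uses from any distribution bounded by $(1+\eta)\pi_v$, while all colors remain equally likely to leave $Q_v$. We write
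\[\pi_v=u+\xi_v+\zeta_v.\]
The \emph{drift} $\zeta_v$ is the sum, over the steps so far, of the expected change in $\pi_v$ given the past. So the \emph{noise} $\xi_v$ is a martingale, and $\xi_v(\Col)=0$. The algorithm tracks both vectors. A node \emph{retires} once it has discarded $\lfloor q/2\rfloor$ colors or $\|\zeta_v\|_1>\eps$. A retired node still receives colors from $Q_v$, but it no longer discards, and $\xi_v,\zeta_v$ are frozen (so the decomposition may cease to hold). Nodes that have not retired are \emph{active}.

Second, the helpers \emph{tilt} their distributions to cancel the noise of the light scales. Let $z^{t,j}:=\sum_{v\in N_{t,j}}\xi^t_v$. Let $y^{t,j}$ be the vector $-\frac{K}{|H_t|}z^{t,j}$ with each coordinate clipped to $[-\delta\nu_j,\delta\nu_j]$, and let $y^t:=\sum_{j\text{ light}}y^{t,j}$. The tilted distributions are
\[\tilde\pi_{vc}:=\pi_{vc}\big(1+y^t_c-\ip{\pi_v}{y^t}\big)\ \text{ for }v\in H_t,\qquad\tilde\pi_v:=\pi_v\ \text{ for }v\in N_t\setminus H_t.\]
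Since $\|y^t\|_\infty\leq4\delta$, we have $(1-8\delta)\pi_v\leq\tilde\pi_v\leq(1+8\delta)\pi_v$.

To round, we use the next lemma, proved in Section \ref{sec:round}. For an integer $D\geq1$, call a $K\times K$ doubly stochastic matrix $x$ \emph{$D$-mixing} if its entries are at most $1/D$ and $x(U,S)\leq1.2|U||S|/K+D/10$ for all $U,S$.

\begin{lemma}\label{lem:round}
If $x$ is $D$-mixing, there is a random perfect matching $M$ from rows to columns with $\Pr[M(v)=c]=x_{vc}$ such that, for all positive functions $f_v$ on the columns,
\[\E\prod_vf_v(M(v))\leq\prod_v\Big(\sum_cx_{vc}f_v(c)^{20}\Big)^{1/20}.\]
\end{lemma}

\begin{mdframed}[hidealllines=true,backgroundcolor=gray!15]
\begin{algorithm}\label{alg}
In step $t$:
\begin{itemize}
\item For $v\in N_{t,j}$, let $\eta_v:=\delta q\omega_j/k_v+\beta$. Choose the least \emph{boost} $\beta=\beta_t\in[0,\delta]$ for which some matrix $x\geq0$ on $N_t\times\Col$ has row sums $1$, column sums at most $1$, and $x_v\leq\tilde\pi_v+\eta_v\pi_v$ for all $v$.
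\item Delete the dummy rows of $x$, and append identical rows to obtain a $K\times K$ doubly stochastic matrix. If no boost works, or this matrix is not $\lfloor q/3\rfloor$-mixing, FAIL.
\item Sample $M$ by Lemma \ref{lem:round}. For each $v\in N_G(w_t)$, give $\{v,w_t\}$ the color $M(v)$ and remove it from $Q_v$.
\item Independently given $M$, each active $v\in N_G(w_t)$ discards at most one more color from $Q_v$. It chooses $c\neq M(v)$ with probability $(\tilde\pi_{vc}+\eta_v\pi_{vc}-x_{vc})/(1-x_{vc})$.
\end{itemize}
\end{algorithm}
\end{mdframed}

After a failure we freeze the state of every node, so that $\xi^t$ and $\zeta^t$ are defined for all $t$.

\begin{observation}\label{obs}
Until the algorithm fails, its coloring is proper, $|Q_v|\geq k_v/2$, and $x_{vc}\leq(1+10\delta)\pi_{vc}\leq3/q$. In particular, the discard probabilities sum to at most $2\eta_v\leq1$. If $R$ is the set of colors that an active $v\in N_G(w_t)$ removes from $Q_v$ in step $t$, then, conditioned on the past,
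\begin{equation}\label{eq:step}
\Pr[c\in R]=\tilde\pi_{vc}+\eta_v\pi_{vc},\qquad\E|R|=1+\eta_v,\qquad\pi_v^{t+1}-\pi_v^t=\frac{|R|\pi^t_v-\one_R}{|Q^t_v|-|R|}.
\end{equation}
The last vector has $\ell_1$ norm $O(1/q)$, so $\|\zeta_v\|_1\leq2\eps$ always. Also, $u+\xi_v+\zeta_v$ is always a probability vector.
\end{observation}

\paragraph{Analysis overview.} We first show that linear functions of the noise obey Bernstein-type bounds (Lemma \ref{lem:mgf}). Since $L\geq10K$, we can then afford a union bound over all sets of neighbors and colors (Lemma \ref{lem:static}). The weights $\omega_j$ are summable, so the first term of $\eta_v$ costs $O(\delta q)$ discards per node in expectation. Equal weights would lose a logarithmic factor; the tilt and the boost are what let us avoid them. We show that both are cheap over the lifetime of a node: the tilts nearly cancel (Lemma \ref{lem:drift}), and large boosts are rare (Lemma \ref{lem:boost}). Finally, a cut argument produces the matrix $x$ (Lemma \ref{lem:feasible}).

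\subsection{Concentration of the noise}

Suppose each offline node $v$ has a positive supermartingale $X_v$ starting at $1$. Suppose also that $X_v$ changes only in steps with $v\in N_t$, by a factor $F_v$ determined by the past and by the colors that $v$ uses and discards. Then at all times
\begin{equation}\label{eq:product}
\E\prod_vX_v^{1/20}\leq1.
\end{equation}
To see this, condition on the past and apply Lemma \ref{lem:round} to $f_v(c)=\E[F_v^{1/20}\mid M(v)=c]$. Discards are independent given $M$, and $\sum_cx_{vc}f_v(c)^{20}\leq\E F_v\leq1$ by Jensen's inequality. So $\prod_vX_v^{1/20}$ is a supermartingale.

A \emph{test} $b$ assigns a non-random vector $b_v^t\in\mathbb R^\Col$ to each pair $(t,v)$ with $v\in N_t$. Unspecified vectors are zero. Let
\[\ip b\xi:=\sum_{t,v}\ip{b_v^t}{\xi_v^t},\qquad\Psi(b):=\sum_v\sum_{t,t'}\frac{\|b_v^t\|_*\,\|b_v^{t'}\|_*}{\max\{k_v^t,k_v^{t'}\}},\qquad\text{where }\|f\|_*^2:=\frac{\|f\|_2^2}K+\eps\|f\|_\infty^2.\]
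To bound $\Psi$ we will use the classical Hardy-type inequality
\begin{equation}\label{eq:hardy}
\sum_{i,i'\geq1}\frac{a_ia_{i'}}{\max\{i,i'\}}\leq4\sum_ia_i^2,
\end{equation}
which follows from $2a_ia_{i'}\leq a_i^2\sqrt{i/i'}+a_{i'}^2\sqrt{i'/i}$.

\begin{lemma}\label{lem:mgf}
There are absolute constants $c_1,C_1>0$ such that $\E e^{\ip b\xi}\leq e^{C_1\Psi(b)}$ for every \emph{admissible} test $b$, meaning one with $\sum_t\|b_v^t\|_\infty/k_v^t\leq c_1$ for all $v$.
\end{lemma}
\begin{proof}
Fix $v$, and index its steps by $k=k_v^t$, which runs through $K,K-1,\dots$. Products and absolute values of vectors are taken coordinatewise. If $\|f\|_\infty\leq k$ and $v$ is active, then by \eqref{eq:step} the change in $\ip f{\pi_v}$ in step $k$ is $O(1)$ in absolute value and has conditional second moment $O(\ip{f^2}{\pi_v}/k^2)$. Hence, for an absolute constant $C\geq1$,
\[\E\big[e^{\ip f{\xi_{k-1}-\xi_k}}\mid\text{past}\big]\leq\exp\big(C\ip{f^2}{u+\xi_k+\zeta_k}/k^2\big).\]
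This also holds, trivially, if $\xi_v$ is frozen. Let $c_1:=1/(80C)$ and
\[B_k:=\sum_{i<k}b_i,\qquad\bar B_k:=\sum_{i<k}|b_i|,\qquad E_k:=\sum_{i<k}\bar B_i^2/i^2,\qquad f_k:=20(B_k+80CE_k).\]
Admissibility gives $\|\bar B_k\|_\infty\leq c_1k$ and $E_k\leq\bar B_k\sum_i|b_i|/i\leq c_1\bar B_k$. So $|f_k|\leq40\bar B_k\leq k$, and
\[X_v:=\exp\Big(\sum_k\ip{f_k}{\xi_{k-1}-\xi_k}-1600C\sum_k\ip{\bar B_k^2}{u+\xi_k+\zeta_k}/k^2\Big)\]
is the final value of a supermartingale as in \eqref{eq:product}. Since $\xi_K=0$, summation by parts gives
\[\tfrac1{20}\ln X_v=\sum_k\ip{b_k}{\xi_k}-80C\sum_k\ip{\bar B_k^2}{u+\zeta_k}/k^2.\]
Finally, $\ip{\bar B_k^2}{u+\zeta_k}\leq2\|\bar B_k\|_*^2\leq2(\sum_{i<k}\|b_i\|_*)^2$, and $\sum_{k>i}k^{-2}\leq1/i$. So \eqref{eq:product} proves the lemma with $C_1=160C$.
\end{proof}

Let $r_v^t$ be the number of colors that $v$ discarded before step $t$. Let $\bar\eta_v^t$ be the sum of $\eta_v$ over the completed earlier steps involving $v$.

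\begin{lemma}\label{lem:static}
With probability $1-O(n4^Ke^{-L})$, for all $t$, all nonempty $U\subseteq N_t$ and all $S\subseteq\Col$:
\begin{itemize}
\item[(a)] $|\xi^t(U,S)|=O\big(\sqrt{L(\sigma+\eps)V_t(U)}+L/\min_{v\in U}k_v\big)$;
\item[(b)] $\sum_{v\in U}k_v\xi_v^t(S)\leq O(\kappa)\cdot\big(q^2+(\sigma+\eps)\sum_{v\in U}k_v\big)$;
\item[(c)] $\sum_{v\in U}(r_v^t\ln2-\bar\eta_v^t)\leq20L$.
\end{itemize}
\end{lemma}
\begin{proof}
By Markov's inequality, an admissible test satisfies $\ip b\xi\leq C_1\Psi(b)+L$ except with probability $e^{-L}$. For (a), take $b_v^t=\pm\lambda\one_S$ for $v\in U$. Then $\Psi(b)\leq\lambda^2(\sigma+\eps)V_t(U)$, and we optimize over $0<\lambda\leq c_1\min_{v\in U}k_v$. For (b), take $b_v^t=\kappa k_v\one_S$ for $v\in U$. For (c), apply \eqref{eq:product} and Markov's inequality with $X_v=2^{r_v}e^{-\bar\eta_v}$ for $v\in U$; this is a supermartingale by \eqref{eq:step}. A union bound over $t,U,S$ completes the proof.
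\end{proof}

We record three consequences of (a). First, as $V_t(U)\leq|U|/q$ and $\eps|U|\leq q$,
\begin{equation}\label{eq:rough}
|\xi^t(U,S)|=O(\kappa)\cdot(\sigma|U|+q).
\end{equation}
Second, for light $j$, splitting $S$ by the sign of $z_c^{t,j}$ and using \eqref{eq:light} gives
\begin{equation}\label{eq:z}
\sum_{c\in S}|z_c^{t,j}|=O\big(\kappa q\,\omega_j^{-3/2}(\sqrt\sigma+\nu_j)\big).
\end{equation}
Third, clipping changes little. For light $j$, by \eqref{eq:z}, $\eps\leq\nu_j^2$ and $\kappa\leq\delta$,
\begin{equation}\label{eq:clip}
\begin{split}
\Big\|y^{t,j}+\frac K{|H_t|}z^{t,j}\Big\|_1&\leq\max_S\Big(4\sum_{c\in S}|z_c^{t,j}|-\delta\nu_j|S|\Big)\\
&=O\Big(\kappa q\nu_j\omega_j^{-3/2}+\frac{\kappa^2q^2\omega_j^{-3}}{\delta\nu_jK}\Big)=O(\kappa q\nu_j\omega_j^{-3}).
\end{split}
\end{equation}

\subsection{Tilts and boosts are cheap}

A node stays in scale $j$ for at most $j$ of its steps. So the noise that a helper cancels keeps changing, and its tilts average out.

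\begin{lemma}\label{lem:drift}
Outside an event of probability at most $n|J|e^{-L}$, if the conclusion of Lemma \ref{lem:static} holds, then $\|\zeta_v^t\|_1=O(\kappa\eps)$ for all $v$ and $t$.
\end{lemma}
\begin{proof}
Fix an offline node $v$ of $G$ and a scale $j$, and write $\nu,\omega,y^{(t)},z^{(t)}$ for $\nu_j,\omega_j,y^{t,j},z^{t,j}$. Let $I$ be the set of times at which $v$ is a helper and $j$ is light, so $|I|\leq K$. We first show that
\begin{equation}\label{eq:Y}
Y:=\sum_c\max_s\Big|\sum_{t\in I,\,t\leq s}y^{(t)}_c\Big|=O(\kappa qK\nu^{1/4}\omega^{-3})=O(\kappa qK\omega^{10}).
\end{equation}
By \eqref{eq:clip}, it suffices to prove this with $z$ in place of $y$.

Split $I$ into $p\leq2K\nu^{1/2}/j$ consecutive blocks, each with at most $\ell:=\lceil j\nu^{-1/2}\rceil\leq2K\nu^{1/2}$ elements. Let $\lambda:=\kappa q\nu^{1/4}/j\leq\kappa$. Given a sign vector $e_B\in\{\pm1\}^\Col$ for each block $B$, consider the test with $b_{v'}^t=\lambda e_B$ for $t\in B$ and $v'\in N_{t,j}$. It is admissible because $\sum_{j/2<k\leq j}1/k\leq2$. By \eqref{eq:light} we have $|N_{t,j}|\leq j\omega^{-3}$, so \eqref{eq:hardy} gives $\Psi(b)\leq8\lambda^2Kj\omega^{-3}$. There are $2^{Kp}\leq e^{Lp}$ such tests. Hence, except with probability $e^{-L}$,
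\[\sum_B\Big\|\sum_{t\in B}z^{(t)}\Big\|_1\leq8C_1\lambda Kj\omega^{-3}+2Lp/\lambda=O(\kappa qK\nu^{1/4}\omega^{-3}).\]
This bounds the contribution of complete blocks. The maximizing sum of each color also contains at most one incomplete block. Let $S_t$ be the set of colors whose incomplete block contains $t$. Then $\sum_t|S_t|\leq K\ell$, so \eqref{eq:z} and Cauchy--Schwarz give
\[\sum_{t\in I}\sum_{c\in S_t}|z_c^{(t)}|=O\big(\kappa q\omega^{-3/2}(\sqrt{K\ell}+K\nu)\big)=O(\kappa qK\nu^{1/4}\omega^{-3}).\]
This proves \eqref{eq:Y}.

By \eqref{eq:step}, the drift of an active $v$ in one step is $(\pi_v-\tilde\pi_v)/(|Q_v|-1)$, up to an $\ell_1$ error of $O(k_v^{-2})$. These errors sum to $O(1/q)=O(\kappa\eps)$. Scale $j$ contributes
\[\sum_tf_c^t\big(\ip{\pi_v^t}{y^{(t)}}-y_c^{(t)}\big),\qquad\text{where }f_c^t:=\pi_{vc}^t/(|Q_v^t|-1),\]
to the main term of $\zeta_{vc}$. Here $t$ ranges over an initial segment of $I$. On this segment, $\pi_{vc}^t=O(\omega^{-3}/K)$ and $f_c^t=O(\omega^{-6}/K^2)$ by \eqref{eq:light}. Both quantities increase until $c$ leaves $Q_v$, and vanish afterwards. Summation by parts therefore shows that the partial sums of $\ip{\pi_v^t}{y^{(t)}}$ are $O(\omega^{-3}Y/K)$ in absolute value. A second summation by parts bounds the contribution of scale $j$ to $\|\zeta_v\|_1$ by $O(\omega^{-9}Y/K^2)=O(\kappa\eps\omega_j)$. Now sum over $j$.
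\end{proof}

Let $\beta_t^*$ be the least $\beta\geq0$ such that
\begin{equation}\label{eq:beta}
|\xi^t(\Nh_t,S)|\leq\frac\delta{16}\big(q+qA_t\sigma+\beta|S|\big)\qquad\text{for all }S\subseteq\Col.
\end{equation}
We will see that a boost of $\beta^*_t$ suffices. To bound the total boost at a node, we cannot take a union bound over one color set per step, as there are too many choices. We instead sample a few of the steps, as in Maurey's empirical method \cite{Pisier}.

\begin{lemma}\label{lem:boost}
Outside an event of probability at most $3ne^{-L}$, if the conclusion of Lemma \ref{lem:static} holds, then $\beta_t^*\leq\delta$ for all $t$, and $\sum_{t:v\in N_t}\beta_t^*\leq\delta q$ for every offline node $v$ of $G$.
\end{lemma}
\begin{proof}
By \eqref{eq:rough}, we have $\beta_t^*\leq\delta$, and \eqref{eq:beta} is strict whenever $|S|\leq q$.

Fix $v$. An \emph{item} is a triple $(t,S,\pm)$ with $v\in N_t$ and $|S|>q$. Its \emph{length} is $3\sqrt{K|S|}$. Its test has $b^t_{v'}=\pm\lambda_t\one_S$ for all $v'\in\Nh_t$, where $\lambda_t:=\kappa q/\sqrt{A_t}\leq2\kappa q$. For a set $\cR$ of items, let $b_\cR$ be the sum of their tests and $\len(\cR)$ the sum of their lengths. Since $\binom Ks\leq e^{2\sqrt{Ks}}$, the sum of $e^{-\len}$ over single items is at most $2K^2e^{-\sqrt K}\leq1$. Thus $\sum_\cR e^{-\len(\cR)}\leq e$. By Lemma \ref{lem:mgf}, except with probability $3e^{-L}$,
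\begin{equation}\label{eq:items}
\ip{b_\cR}\xi\leq C_1\Psi(b_\cR)+\len(\cR)+L\qquad\text{whenever $b_\cR$ is admissible.}
\end{equation}

Fix an outcome satisfying \eqref{eq:items}, and suppose that $\sum_{t:v\in N_t}\beta_t^*>\delta q$. For each such $t$ with $\beta_t^*>0$, choose an item $(t,S_t,\pm)$ that makes \eqref{eq:beta} tight. With $\sigma_t=|S_t|/K$, this means
\[\pm\xi^t(\Nh_t,S_t)=\tfrac\delta{16}g_t,\qquad g_t:=q+qA_t\sigma_t+\beta_t^*|S_t|.\]
Let $I$ be a minimal set of these times with $\sum_{t\in I}(\beta_t^*+q/|S_t|)\geq\delta q$. Put $\mu_t:=\kappa q/|S_t|$. Then
\[\sum_{t\in I}\mu_t\leq\kappa(\delta q+1)\leq\kappa q,\qquad\Gamma:=\sum_{t\in I}\mu_tg_t\geq\kappa\delta q^2=\delta L/\kappa.\]
Form $\cR$ by keeping the item of each $t\in I$ independently with probability $\mu_t/\lambda_t=\sqrt{A_t}/|S_t|\leq1$. Given that a particular item is kept, the sum of $\lambda_t$ over $\cR$ has expectation at most $3\kappa q$. So with conditional probability at least $1/2$ this sum is at most $c_1q$, and then $b_\cR$ is admissible. Taking expectations over $\cR$ only, we get
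\begin{align*}
\E\big[\ip{b_\cR}\xi\cdot\one[b_\cR\text{ admissible}]\big]&\geq\delta\Gamma/32,\\
\E\,\Psi(b_\cR)&\leq8\sum_{t\in I}\mu_t^2|S_t|+2\sum_{t\in I}\mu_t\lambda_t\sigma_tA_t^{3/2}\leq8\kappa\Gamma,\\
\E\,\len(\cR)&=\sum_{t\in I}\mu_t\cdot\frac{3K\sqrt{\sigma_tA_t}}{\kappa q}\leq\kappa\Gamma.
\end{align*}
The second line uses $\|\one_{S_t}\|_*^2\leq2\sigma_t$, with \eqref{eq:hardy} for the terms $t\neq t'$ and \eqref{eq:heavy} for the terms $t=t'$. The third uses $3K\leq\kappa^2q^2$. Now \eqref{eq:items} gives $\delta\Gamma/32\leq O(\kappa/\delta)\Gamma$, which is false for small $\kappa$.
\end{proof}

\subsection{The algorithm does not fail}

\begin{lemma}\label{lem:feasible}
Assume the conclusions of Lemmas \ref{lem:static}--\ref{lem:boost}. If the algorithm reaches step $t$ with at most $\kappa q$ retired nodes in $N_t$, then it does not fail in this step, and $\beta_t\leq\beta_t^*$.
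\end{lemma}
\begin{proof}
The norm $\|\pi_v-u-\xi_v\|_1$ is $O(\kappa\eps)$ for active nodes and $O(1)$ for retired ones. Together with \eqref{eq:rough}, this gives
\begin{equation}\label{eq:pi}
\sum_{v\in N_t}\|\pi_v-u-\xi_v\|_1=O(\kappa q),\qquad\big|\pi(U,S)-\sigma|U|\big|=O(\kappa)\cdot(\sigma|U|+q)\quad\text{for all }U,S.
\end{equation}

\emph{The tilt cancels the light scales.} Fix a light $j$, and write $y,z$ for $y^{t,j},z^{t,j}$. By \eqref{eq:light}, $V_t(H_t)\leq8\omega_j^{-3}$. So Lemma \ref{lem:static}(a) and \eqref{eq:pi} give
\begin{equation}\label{eq:helpers}
\|y\|_\infty\cdot\Big\|\sum_{v\in U}(\pi_v-u)\Big\|_1=O(\nu_j\kappa q\omega_j^{-3/2})=O(\kappa q\omega_j)\qquad\text{for all }U\subseteq H_t.
\end{equation}
Scale $j$ contributes $y\cdot\sum_{v\in H_t}\pi_v-\sum_{v\in H_t}\ip{\pi_v}y\pi_v$ to $\sum_v(\tilde\pi_v-\pi_v)$, where the first product is coordinatewise. By \eqref{eq:helpers} and \eqref{eq:clip}, the first term is within $\ell_1$ distance $O(\kappa q\omega_j)$ of $-z$. For the second, split $H_t$ by the sign of $\ip{\pi_v}y$ and apply \eqref{eq:helpers}. This bounds its $\ell_1$ norm by $|y(\Col)|+O(\kappa q\omega_j)$. Moreover, $|y(\Col)|=O(\kappa q\omega_j)$ by \eqref{eq:clip}, since $z(\Col)=0$. Summing over the light scales,
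\begin{equation}\label{eq:cancel}
\tilde\pi(N_t,T)\leq m\tau+\xi(\Nh_t,T)+O(\kappa q)\qquad\text{for all }T\subseteq\Col.
\end{equation}

\emph{The matrix $x$ exists for $\beta=\beta_t^*$.} By max-flow min-cut, it suffices to check that for all $U\subseteq N_t$ and all partitions $\Col=S\cup T$,
\begin{equation}\label{eq:hall}
\tilde\pi(U,T)\leq|T|+\sum_{v\in U}\eta_v\pi_v(S).
\end{equation}
Since $\omega_j\geq\nu_j$, we have $\eta_v\geq\delta\eps$ and $\eta_v\geq\delta q^2/(2k_v^2)$.

Suppose first that $|U|\leq K/2$ and \eqref{eq:hall} fails. Let $a_v:=1.1\pi_v(T)-\eta_v\leq2.2|T|/k_v$. Then $\sum_{v\in U}a_v>|T|$, so $T\neq\emptyset$. Retired nodes contribute at most $0.1|T|$ to this sum, and active nodes with $a_v\leq1.6\tau$ contribute at most $0.8|T|$. So the set $U'$ of remaining nodes contributes more than $0.1|T|$, which forces $V_t(U')\geq1/22$. Each $v\in U'$ has $\xi_v(T)\geq\pi_v(T)-\tau-O(\kappa\eps)\geq(\tau+\eta_v)/3$. The two lower bounds on $\eta_v$ now give
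\[\sum_{v\in U'}k_v\xi_v(T)=\Omega(\delta)\cdot\Big(q^2+(\tau+\eps)\sum_{v\in U'}k_v\Big),\]
contradicting Lemma \ref{lem:static}(b).

Now suppose that $|U|>K/2$, and let $W:=N_t\setminus U$. By \eqref{eq:pi},
\[\tilde\pi(W,T)\geq\frac\tau2|W|-O(\kappa q),\qquad\sum_{v\in U}\eta_v\pi_v(S)\geq\frac\sigma2\sum_{v\in U}\eta_v-O(\kappa q).\]
For the second bound we applied \eqref{eq:pi} to the sets $\{v\in U:\eta_v>s\}$ and integrated over $s\in[0,1]$. By \eqref{eq:cancel} and $m\tau\leq|T|-\delta q\tau$, inequality \eqref{eq:hall} therefore follows from
\begin{equation}\label{eq:need}
\xi(\Nh_t,T)+O(\kappa q)\leq\delta q\tau+\frac\tau2|W|+\frac\sigma2\sum_{v\in U}\eta_v.
\end{equation}
The right side is at least $\delta q/4$, because $\sum_{v\in U}\eta_v\geq\delta q/2$. It is also at least $\frac{\sigma\tau}2\sum_{v\in N_t}\eta_v=\frac{\sigma\tau}2(\delta qA_t+m\beta)$. Averaging the two bounds, it is at least
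\[\frac{\delta q}8+\frac{\min\{\sigma,\tau\}}8\Big(\delta qA_t+\frac{K\beta}2\Big).\]
Since $\xi(\Nh_t,T)=-\xi(\Nh_t,S)$, applying \eqref{eq:beta} to the smaller of $S$ and $T$ proves \eqref{eq:need}. Hence $\beta_t\leq\beta_t^*$.

\emph{The completed matrix is mixing.} There are $r\geq q$ identical appended rows, so their entries are at most $1/q$. All other entries are at most $3/q$. The total mass of the appended rows on $S$ equals that of the dummy rows plus the unused capacity of $S$, which is at most $(1+10\delta)r\sigma+\lceil\delta q\rceil$. By \eqref{eq:pi}, any set $U$ of rows of the completed matrix therefore has mass at most $(1+O(\delta))\sigma|U|+O(\delta q)$ on $S$. For small $\delta$, the matrix is $\lfloor q/3\rfloor$-mixing.
\end{proof}

\begin{theorem}\label{thm:alg}
There are constants $C,c>0$ such that, for $C\sqrt\Delta\leq q\leq\Delta$, Algorithm \ref{alg} computes a $(\Delta+q)$-edge-coloring with probability at least $1-ne^{-cq^2}$.
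\end{theorem}
\begin{proof}
For large $C$ we have $L\geq10K$. So the conclusions of Lemmas \ref{lem:static}--\ref{lem:boost} all hold with probability $1-O(n4^Ke^{-L})\geq1-ne^{-L/2}$. Assume that they do. We show by induction on $t$ that step $t$ does not fail and that $\beta_t\leq\beta_t^*$.

By the inductive hypothesis and Lemma \ref{lem:boost}, every $v\in N_t$ has $\bar\eta_v^t\leq\delta q(2\sum_j\omega_j+1)\leq q/20$. By Lemma \ref{lem:drift}, no node retires because of its drift. So every retired $v\in N_t$ has $r_v^t=\lfloor q/2\rfloor$, and hence $r_v^t\ln2-\bar\eta_v^t\geq q/4$. By Lemma \ref{lem:static}(c), there are at most $80L/q\leq\kappa q$ such nodes. Lemma \ref{lem:feasible} completes the induction, and the coloring is proper by Observation \ref{obs}.
\end{proof}

The upper bound of Theorem \ref{thm:main} follows by taking $q$ to be a large constant times $\sqrt{\Delta+\log n}$, and running greedy instead if $q>\Delta$.

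\begin{remark}
Appendix \ref{sec:lower} shows that both terms under the square root are needed, by any algorithm.
\end{remark}

\section{Rounding along short alternating cycles}\label{sec:round}

For the uniform matrix, Lemma \ref{lem:round} holds with exponent $2$ by a theorem of Carlen, Lieb and Loss \cite{CLL}, from which Eberhard \cite{Eberhard} derived a Bernstein-type bound. We borrow the semigroup interpolation of \cite{CLL}, and apply it to a Markov chain that switches along short alternating cycles. The cycles come from an alternating random walk, like the one used by Goel, Kapralov and Khanna \cite{GKK}.

\begin{proof}[Proof of Lemma \ref{lem:round}]
Fix any bijection $M$ from rows to columns, and identify each column with its row under $M$. Then $x$ becomes a doubly stochastic transition matrix $P$ on the rows. We first show that $P$ is a nonnegative combination of (indicator matrices of) directed cycles of length at most $20$, with loops allowed.

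\emph{Short routes.} Every row and column of $P$ is a mixture of uniform distributions on $D$-element sets. So for all $i,j$ and $S$, both $\sum_{l\in S}P^2_{il}$ and $\sum_{l\in S}P^2_{lj}$ are at most $1.2|S|/K+0.1$. Thus $\sum_l\max\{P^2_{il},P^2_{lj}\}\leq1.4$, and so $\sum_l\min\{P^2_{il},P^2_{lj}\}\geq1/2$.

Define a random four-step walk from $i$ to $j$ as follows. Choose its midpoint $l$ with probability proportional to $\min\{P^2_{il},P^2_{lj}\}$. Draw each half as a two-step $P$-walk conditioned on its endpoints. The first half is $(i,a,l)$ with probability at most $2P_{ia}P_{al}$, and the second is $(l,a,j)$ with probability at most $2P_{la}P_{aj}$. Let $F_{ij}$ be the matrix of expected arc counts of this walk. If $Z\geq0$ has row and column sums at most $1$, each of the four steps contributes at most $2P$ to $F(Z):=\sum_{i,j}Z_{ij}F_{ij}$. So $F(Z)\leq8P$.

\emph{Closing up walks.} Let $R$ be a circulation with $P/2\leq R\leq P$, and let $r_i\in[1/2,1]$ be its row sums. Start mass $r_i$ at each $i$ and run the chain with transition probabilities $R_{ij}/r_i$ for $16$ steps. Since $r$ is stationary, the total arc count is $16R$. Let $Z(R)_{ij}$ be the mass of walks that start at $j$ and end at $i$. The row and column sums of $Z(R)$ are the $r_i$. Closing each walk by the short route from $i$ to $j$ shows that $16R+F(Z(R))$ is a nonnegative combination of closed walks of length $20$.

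In particular, $F(Z(R))$ is a circulation. So the continuous map $R\mapsto P-F(Z(R))/16$ sends the compact convex set of circulations between $P/2$ and $P$ to itself. By Brouwer's theorem it has a fixed point, where $16P=16R+F(Z(R))$. Splitting the closed walks into cycles gives the claimed decomposition $P=\sum_\gamma\theta_\gamma\one_\gamma$.

\emph{The distribution.} Fix such a decomposition for every $M$, and define a continuous-time Markov chain on bijections: at rate $\theta_\gamma$, every row on $\gamma$ takes the column of its successor on $\gamma$. From any state, row $v$ is then assigned column $c$ at total rate $x_{vc}$. Let $\mathcal L$ be the generator, and draw $M$ from a stationary distribution, so that $\E[\mathcal L\Phi(M)]=0$ for every function $\Phi$. Since $\mathcal L\one[M(v)=c]=x_{vc}-\one[M(v)=c]$, the marginals of $M$ are $x$.

Normalize so that $\sum_cx_{vc}f_v(c)^{20}=1$. For $s\geq0$, let
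\[\phi_{v,s}:=e^{-s}f_v^{20}+1-e^{-s},\qquad\Phi_s(M):=\prod_v\phi_{v,s}(M(v))^{1/20}.\]
Suppose that switching along $\gamma$ turns $M$ into $M'$. As $\gamma$ has at most $20$ rows, the AM--GM inequality gives
\[\frac{\Phi_s(M')}{\Phi_s(M)}-1\leq\frac1{20}\sum_{v\in\gamma}\Big(\frac{\phi_{v,s}(M'(v))}{\phi_{v,s}(M(v))}-1\Big).\]
Sum this with weights $\theta_\gamma$, and use $\sum_cx_{vc}\phi_{v,s}(c)=1$ and $\partial_s\phi_{v,s}=1-\phi_{v,s}$. We obtain
\[\mathcal L\Phi_s(M)\leq\frac{\Phi_s(M)}{20}\sum_v\Big(\frac1{\phi_{v,s}(M(v))}-1\Big)=\partial_s\Phi_s(M).\]
So $\E\Phi_s(M)$ is nondecreasing in $s$, and $\E\Phi_0(M)\leq\lim_{s\to\infty}\E\Phi_s(M)=1$.
\end{proof}

\section{A deterministic algorithm}\label{sec:det}

Lemmas \ref{lem:drift} and \ref{lem:boost} need the input to be fixed in advance. With larger weights $\omega_j$ we can do without both.

\begin{proof}[Proof of Theorem \ref{thm:det}]
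Let $q$ be a large constant times $\sqrt{\Delta\log n\cdot\log(2+\Delta/\log n)}$. We may assume $q\leq\Delta$, as otherwise greedy suffices. Since $|J|=O(\log(2+\Delta/\log n))$, the quantity $L':=L/|J|$ is at least a large constant times $\Delta\log n$. Modify Algorithm \ref{alg} by replacing $\omega_j$ with $\max\{\omega_j,1/|J|\}$ and declaring all scales heavy. We still have $\nu_j\leq\omega_j\leq1$ and $\sum_j\omega_j=O(1)$.

Run this algorithm against any deterministic adaptive adversary. Inequality \eqref{eq:product} remains valid. The proof of Lemma \ref{lem:mgf} indexes the steps of $v$ by $k$, so it applies to tests specified in terms of pairs $(v,k)$; if $v$ never reaches $k$, we append steps in which it is frozen. Dummy nodes contribute zero to the left sides in Lemma \ref{lem:static}. So each inequality of that lemma is specified by a color set and at most $\Delta$ pairs $(v,k)$, and there are $n^{O(\Delta)}$ choices. By a union bound, with positive probability the conclusion of Lemma \ref{lem:static} holds, even with $L'$ in place of $L$.

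Assume that it does. There is no tilt, so $\|\zeta_v\|_1=O(1/q)=O(\kappa\eps)$. Since $V_t(N_t)\leq|J|A_t$, part (a) gives $|\xi^t(N_t,S)|=O(\kappa q)(1+\sqrt{A_t\sigma})$ for $|S|\geq q$. Smaller sets are covered by \eqref{eq:rough}. Hence $\beta_t^*=0$ for all $t$. The proofs of Lemma \ref{lem:feasible} and Theorem \ref{thm:alg} now show that the algorithm never fails.

So the adversary has no winning strategy in the online coloring game with $\Delta+q$ colors. This is a finite game of perfect information, so the coloring player has a winning strategy (cf.\ \cite{BBKTW}). That strategy is the required algorithm.
\end{proof}

\appendix
\section*{APPENDIX}
\section{Lower bounds for all algorithms}\label{sec:lower}

The $\Omega(\sqrt\Delta)$ bound below is due to \cite{CW,CPW}; we include a proof of the form we need. The other bounds are quantitative versions of the pigeonhole argument of \cite{BMN}.

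\begin{theorem}\label{thm:lower}
Let $\Delta$ exceed an absolute constant, and let $n\geq4\Delta$. Suppose an online algorithm $(\Delta+q)$-edge-colors every $n$-node bipartite graph of maximum degree $\Delta$ with probability at least $1/2$. Then $q=\Omega(\min\{\Delta,\sqrt{\Delta+\log n}\})$. If the algorithm is deterministic, then $q=\Omega(\min\{\Delta,\sqrt{\Delta\log(n/\Delta)}\})$.
\end{theorem}
\begin{proof}
Numbering colors in order of first use, we may assume that the palette is $[K]$, where $K=\Delta+q$. Instances are padded to $n$ nodes with isolated nodes.

\emph{The bound $q=\Omega(\sqrt\Delta)$.} Assume $q\leq\sqrt\Delta$, and let $r:=\lfloor\Delta/2\rfloor$. Use two copies of $K_{\Delta,\Delta-r}$ to bring $2\Delta$ offline nodes to degree $\Delta-r$, and condition on the resulting coloring. Choose a uniformly random set $U$ of $\Delta$ offline nodes, and present $r$ online nodes with neighborhood $U$.

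Let $X_c$ count the nodes of $U$ at which $c$ is available before these last arrivals. Then $\sum_cX_c=\Delta(r+q)$, and success requires $\sum_c\min\{X_c,r\}\geq\Delta r$. So success implies $\sum_c|X_c-r|\leq2Kq$, and hence that at least half of the colors have $|X_c-r|\leq4q$.

Each $X_c$ is hypergeometric. If $c$ is available at between $\Delta/2$ and $3\Delta/2$ offline nodes, then by Stirling's formula each value of $X_c$ has probability $O(1/\sqrt\Delta)$. Otherwise $|\E X_c-r|=\Omega(\Delta)$, and Chebyshev's inequality applies. In both cases $\Pr[|X_c-r|\leq4q]=O((q+1)/\sqrt\Delta)$. By Markov's inequality, the success probability is $O((q+1)/\sqrt\Delta)$, so $q=\Omega(\sqrt\Delta)$.

\emph{A gadget.} We may now assume $q+1\leq\Delta/2$. For a multiple $N$ of $\Delta$, use copies of $K_{\Delta,\Delta-1}$ to bring $N$ offline nodes to degree $\Delta-1$. Each then has $q+1$ available colors. A uniformly random set of $q+1$ colors avoids those of a given node with probability
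\[\prod_{i=0}^q\Big(1-\frac{q+1}{K-i}\Big)\geq\phi:=e^{-2(q+1)^2/\Delta}.\]
So for some set $S$ of $q+1$ colors, at least $\phi N$ nodes have no available color in $S$. Call these nodes \emph{bad}. An online node with $\Delta$ bad neighbors cannot be colored, since only $\Delta-1$ colors lie outside $S$. With one final online node, the gadget has at most $2N$ nodes.

\emph{Deterministic algorithms.} The adversary knows the bad nodes, so success requires $\phi N<\Delta$. Taking $N=\Delta\lfloor n/(2\Delta)\rfloor$ gives $q=\Omega(\sqrt{\Delta\log(n/\Delta)})$.

\emph{Randomized algorithms.} By the first bound, we may assume $\ln n\geq\Delta$. Take $N=\Delta^2\lceil1/\phi\rceil$, and join the final node to a uniformly random set of $\Delta$ offline nodes. They are all bad with probability at least $\phi^\Delta(1-1/\Delta)^\Delta\geq\phi^\Delta/4$. On $\lceil4\phi^{-\Delta}\rceil$ independent gadgets presented in sequence, the algorithm therefore succeeds with probability at most $1/e$. This instance has at most $20\Delta^2e^{4(q+1)^2}$ nodes, so that number must exceed $n$. Hence $q=\Omega(\sqrt{\log n})$.
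\end{proof}

\end{document}
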